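\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{tikz}
\usetikzlibrary{cd}

\newcommand{\bk}{\Bbbk}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\coh}{\mathsf{H}}
\newcommand{\p}{{}^p}
\newcommand{\Dbc}{D^{\mathrm{b}}_{\mathrm{c}}}
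\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\pr}{\mathrm{pr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{A converse to the decomposition theorem over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex quasi-projective variety. We determine, in terms of the answer over $\Q$, which complexes occur as shifted direct summands of $f_*\Z$ for a projective map $f: Y \to X$ with $Y$ smooth. The only new constraint comes from stable cohomology operations. For summands of the perverse cohomology sheaves there is no new constraint at all. As an application, we classify the summands of the integral nearby and vanishing cycles of one-parameter degenerations.
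\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Let $X$ be a smooth complex quasi-projective variety, and let $\bk$ be a subring of $\Q$. Call an object of $\Dbc(X,\bk)$ \emph{pure} if, up to shift, it is a direct summand of $f_*\bk_Y$ for some smooth variety $Y$ and some projective map $f: Y \to X$. For $\bk = \Q$, the decomposition theorem~\cite{bbd} says that pure objects are semisimple. Over other rings this fails. The mixed modular derived category~\cite{ar}, in which Achar~\cite{achar} constructed nearby cycles, recovers a theory of weights by letting parity sheaves~\cite{jmw} stand in for pure objects. But parity sheaves live only on special stratified spaces. What the pure objects are in general is the guiding question of Hone and Williamson~\cite[Question~1.1]{hw}.

In this paper, we reduce that question to the case $\bk = \Q$. If $\cF$ is pure, then so is $\cF_\Q = \Q \otimes \cF$. Conversely, let $\cF \in \Dbc(X,\bk)$ be any object such that $\cF_\Q$ is pure. We will prove the following statements.
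\begin{enumerate}
\item If $\cF$ is perverse, then it is a direct summand of $\p\coh^i(f_*\bk_Y)$ for some $i$ and some $f$ as above (Theorem~\ref{thm:perverse}).
\item The object $\cF$ is pure if and only if, up to shift, it is a direct summand of $h_*\bk_Z$ for some \emph{continuous} map $h$ from a topological space $Z$ to $X$ (Theorem~\ref{thm:criterion}). Equivalently, a canonical map $\cF \to \cA(\cF)$ built from stable cohomology operations is split injective.
\item If $\cF$ is a torsion-free perverse sheaf, and if all primes $p \le \dim \operatorname{supp} \cF$ are invertible in $\bk$, then $\cF$ is pure (Theorem~\ref{thm:largep}).
\end{enumerate}
The first and third statements also hold over $\Z_p$. The first applies to every torsion perverse sheaf, and to every integral form of a pure rational perverse sheaf. Thus, every integral failure of semisimplicity that is compatible with the rational theorem actually occurs. The third implies that $\IC(Z,\Z_p)$ is pure for every irreducible closed subvariety $Z \subset X$ and every $p > \dim Z$.

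\subsection{The decomposition theorem with integer coefficients}

The known positive results restrict the map $f$. For even maps, $f_*\bk_Y$ is a parity complex~\cite{jmw}. With coefficients in a field or a complete local ring, McNamara~\cite{mcnamara} and Hone--Williamson~\cite{hw} found a canonical summand, the \emph{geometric extension}, that occurs for every resolution of a given variety. There is a similar statement for maps extending a given smooth family~\cite{hw}. These papers describe summands that must occur. We describe all summands that can occur.

On the negative side, there are many examples. See~\cite{williamson} for torsion in Schubert varieties, and~\cite{agz} for a semistable family that violates the invariant cycle theorem over $\Z$.

\subsection{Nearby cycles}

Near a point of a curve, a perverse sheaf is determined by its nearby and vanishing cycles~\cite{beilinson}, that is, by a \emph{gluing datum}
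\[
\can: \Psi \to \Phi, \qquad \var: \Phi \to \Psi .
\]
A datum that comes from a projective degeneration with smooth total space satisfies two classical conditions over $\Q$: the monodromy is quasi-unipotent, and $\Phi_\Q = \operatorname{im} \can \oplus \ker \var$. We will show that every gluing datum over $\Z$ satisfying these two conditions is a direct summand of one that comes from such a degeneration (Theorem~\ref{thm:gluing}). This concerns classical nearby cycles; we make no claim about the $t$-exactness hypothesis in~\cite{achar}.

\subsection{Gluing torsion to a pure object}

The proof has three ingredients. First, an Eilenberg--Mac Lane space over $X$ with \emph{finite} homotopy groups can be approximated by singular projective $X$-varieties. Second, a torsion line bundle lets us glue such a space to a smooth variety that accounts for $\cF_\Q$. Third, the resulting singular variety can be replaced by a smooth one, because the obstruction to doing so is torsion, and multiple fibers kill it.

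Several of these ideas have precedents. That a multiple fiber obstructs the invariant cycle theorem is classical (see the introduction of~\cite{agz}). The families in Section~\ref{sec:multiple} imitate root stacks~\cite{cadman} by means of Godeaux--Serre varieties~\cite{serre}, whose use in realizing torsion classes goes back to~\cite{ah}. The quadric in that section is a relative form of the one in~\cite{adf}. The example in Section~\ref{ss:steenrod} follows Carlsson's method~\cite{carlsson}.

The varieties $Y$ that we produce have large dimension, and we do not claim that the projectors onto our summands are given by algebraic cycles. The smoothness of $X$ cannot be dropped (Section~\ref{ss:node}).

\subsection{Contents of the paper}

Section~\ref{sec:prelim} fixes conventions, and Section~\ref{sec:operations} defines the functor $\cA$. The geometric constructions occupy Sections~\ref{sec:multiple} and~\ref{sec:models}. They are combined in Section~\ref{sec:main}, where the three statements above are proved. Section~\ref{sec:nearby} treats nearby cycles, and Section~\ref{sec:examples} gives examples.

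\section{Preliminaries}
\label{sec:prelim}

\subsection{Sheaves}

A \emph{variety} is a reduced quasi-projective scheme over $\C$, with its classical topology. It need not be connected. Throughout, $X$ is a smooth variety, and $\bk$ is a subring of $\Q$.

All sheaf functors are derived. We regard the derived category $D(S,\bk)$ of a space $S$ as an $\infty$-category, so diagrams are homotopy coherent and limits are homotopy limits. We identify an object $\cF$ with the presheaf $O \mapsto R\Gamma(O,\cF)$. The symbols $D^{\ge c}$ and $\tau^{\le c}$ refer to the standard $t$-structure. The perverse $t$-structure is the usual one, which agrees with the standard one on a point. For a closed subset $B \subset S$, we regard $\bk_B$ as a sheaf on $S$. We write $\cF/n$ for the cone of multiplication by $n$ on $\cF$. Its identity map is killed by $n$.

An object $\cG$ has \emph{finite injective dimension} if there is an integer $c$ such that
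\begin{equation}\label{eqn:injdim}
\Hom(\cQ,\cG) = 0 \qquad\text{for all $\cQ \in D^{\ge c}$.}
\end{equation}
In that case, $\Hom({-},\cG)$ inverts every map whose cone lies in $D^{\ge c}$.

\begin{lem}\label{lem:injdim}
For a variety $S$, every $\cG \in \Dbc(S,\bk)$ has finite injective dimension.
\end{lem}
\begin{proof}
By Verdier duality, $\Hom(\cQ,\cG) \cong \Hom(R\Gamma_c(\cQ \otimes \D\cG),\bk)$. If $\cQ \in D^{\ge c}$ with $c$ large, then $R\Gamma_c(\cQ \otimes \D\cG)$ lies in degrees${}\ge 2$. Since $\bk$ has global dimension${}\le 1$, the group vanishes.
\end{proof}

We will also use two standard facts. For constructible complexes, $\Hom(\cF_\Q,\cG_\Q) \cong \Q \otimes \Hom(\cF,\cG)$. Every object of $\Dbc(S,\Z/n)$ is represented by a bounded complex of constructible sheaves. (By~\cite[\S6.1.2]{bbd}, the latter can be checked in the \'etale topology, where it holds because every sheaf of $\Z/n$-modules is the union of its constructible subsheaves~\cite[IX.2.9]{sga4}.)

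\subsection{Pure objects}

For a map of varieties $f: Y \to X$, put $\sC(Y) = f_*\bk_Y$.

\begin{defn}
An object $\cF \in \Dbc(X,\bk)$ is \emph{pure} if $\cF[-m]$ is a direct summand of $\sC(Y)$ for some integer $m$ and some smooth variety $Y$ that is projective over $X$.
\end{defn}

Multiplying $Y$ by an elliptic curve lets us replace $m$ by $m+1$. Using disjoint unions, we deduce that direct sums of pure objects are pure. By Poincar\'e duality, so are their Verdier duals.

\section{Cohomology operations}
\label{sec:operations}

\subsection{Stable operations}

For a perfect complex $V$ of $\bk$-modules, with dual $V^\vee$, let $\cA(V)$ be the spectrum of all maps of spectra $V^\vee \to \bk$. It is a $\bk$-module through the target. Forgetting linearity gives a natural map $\eta: V \to \cA(V)$. The functor $\cA$ is exact, so it extends uniquely to a colimit-preserving endofunctor of $D(\bk)$. By~\cite[Proposition~7.1.2.4]{lurie}, this extension is $A \otimes_\bk ({-})$ for a $\bk$-$\bk$-bimodule spectrum $A$.

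The group $\coh^i(A)$ consists of the stable cohomology operations of degree $i$ with coefficients in $\bk$. It vanishes for $i < 0$, and $\eta$ identifies $\coh^0(A)$ with $\bk$. For $i > 0$, by~\cite{cartan},
\begin{equation}\label{eqn:cartan}
\text{$\coh^i(A)$ is a finite $\bk$-module, and it has $p$-torsion only if $i \ge 2p-1$.}
\end{equation}

For a complex of sheaves $\cF$, define $\cA(\cF)$ by applying $\cA$ to sections and sheafifying. This operation commutes with taking stalks, and there is a natural map
\[
\eta_\cF: \cF \to \cA(\cF).
\]
The bimodules $\tau^{\le i}A$ give rise in the same way to a sequence
\[
\cF = \cA_0(\cF) \to \cA_1(\cF) \to \cdots \to \cA(\cF).
\]
Since $\bk \otimes_\Z \bk = \bk$, a discrete bimodule is just a $\bk$-module. We therefore have distinguished triangles
\begin{equation}\label{eqn:layers}
\cA_{i-1}(\cF) \to \cA_i(\cF) \to \coh^i(A) \otimes^L_\bk \cF[-i] \to.
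\end{equation}
If $\cF \in D^{\ge a}$, then the cone of $\cA_i(\cF) \to \cA(\cF)$ lies in $D^{\ge a+i}$.

\begin{lem}\label{lem:topological}
Let $h: Z \to X$ be a continuous map. If $\cF$ is a direct summand of a shift of $h_*\bk_Z$, then $\eta_\cF$ is split injective.
\end{lem}
\begin{proof}
By naturality, we may assume that $\cF = h_*\bk_Z$. Every complex of $\bk$-modules is the sum of its cohomology groups, so $\bk \to A$ has a left $\bk$-linear retraction. The object $\cA(\bk_Z)$ is the constant sheaf with value $A$. The composition $\cA(h_*\bk_Z) \to h_*\cA(\bk_Z) \to h_*\bk_Z$ is then a retraction of $\eta_\cF$.
\end{proof}

\subsection{Eilenberg--Mac Lane spaces}

By a \emph{space over} a variety $S$, we mean a covariant functor $Z$ from open subsets of $S$ to homotopy types. Let $\sC(Z) \in D(S,\bk)$ be the sheafification of the presheaf of cochains $O \mapsto C^*(Z(O),\bk)$. A map of varieties $f: Y \to S$ defines a space $O \mapsto f^{-1}(O)$ over $S$, and its sheaf of cochains is $f_*\bk_Y$.

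For $\cF \in \Dbc(S,\bk)$, define a space over $S$ by
\[
\sE_\cF(O) = \Map_{D(\bk)}(R\Gamma(O,\cF),\bk).
\]
By adjunction, a map $Z \to \sE_\cF$ is the same as a map of presheaves $\cF \to C^*(Z({-}),\bk)$. In particular, there is a tautological map
\[
s_\cF: \cF \to \sC(\sE_\cF).
\]
Each $x \in S$ has a basis of neighborhoods $O$ with $R\Gamma(O,\cF) \cong \cF_x$. Hence
\begin{equation}\label{eqn:stalk}
\sC(\sE_\cF)_x \cong C^*(\Map(\cF_x,\bk),\bk) = C^*(\Omega^\infty \cF_x^\vee,\bk).
\end{equation}
The base point $0$ gives a splitting $\sC(\sE_\cF) = \bk_S \oplus \tilde\sC(\sE_\cF)$.

\begin{lem}\label{lem:stable}
The map $s_\cF$ factors as $\cF \xrightarrow{\eta} \cA(\cF) \to \tilde\sC(\sE_\cF)$. If $\cF \in D^{\ge k+1}$ with $k \ge 1$, then the cone of the second map lies in $D^{\ge 2k}$.
\end{lem}
\begin{proof}
The second map is induced by the counit $\Sigma^\infty\Omega^\infty V^\vee \to V^\vee$. For $V = \cF_x$, the spectrum $V^\vee$ is $k$-connective. By the Freudenthal suspension theorem, the fiber of the counit is $2k$-connective. Now use~\eqref{eqn:stalk}.
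\end{proof}

\section{Multiple fibers}
\label{sec:multiple}

In this section, we show that certain maps out of the cohomology of open or singular varieties factor through pure objects. Fix an integer $n \ge 1$. In the next two lemmas, $\bar V$ is a smooth variety, $D = D_1 \cup \cdots \cup D_l$ is a simple normal crossings divisor in it, and $j: V \hookrightarrow \bar V$ is the complement.

\begin{lem}\label{lem:root}
There is a smooth variety $Y$ and a projective map $f: Y \to \bar V$ with the following properties.
\begin{enumerate}
\item The map $\bk_V \to j^*f_*\bk_Y$ is split injective.\label{it:split}
\item The map $\bk_{\bar V}/n \to f_*\bk_Y/n$ factors through $j_*\bk_V/n$.\label{it:kill}
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $\bar V$ is connected, of dimension $d$. Let $\sigma_i$ be the canonical section of $\cO(D_i)$. Choose a line bundle $H$ such that each $H^n(-D_i)$ is generated by a finite-dimensional space of sections $\Gamma_i$. Let $N$ be large, and put $r = N+d+1$.

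Let $P \to \bar V$ be the $\bP^{2N+1}$-bundle with homogeneous coordinates $x_0, \ldots, x_N$ in $\cO(1)$ and $y_0, \ldots, y_N$ in $\cO(1) \otimes H^{-1}$. For each $i$, choose general forms of degree $n$
\[
F_{i1}, \ldots, F_{ir} \in \C[x],
\qquad
G_{i1}, \ldots, G_{ir} \in \Gamma_i \otimes \C[y].
\]
Since $r > N+d$, the $F_{ik}$ have no common zero on $\bP^N$, and the $G_{ik}$ have none on $\bar V \times \bP^N$. Define $Y_i^\circ \subset P|_V$ by the equations
\begin{equation}\label{eqn:root}
F_{ik}(x) = \sigma_i\, G_{ik}(y), \qquad 1 \le k \le r.
\end{equation}
These are general members of a linear system in $\cO(n)$ that has no base point over $V$. By Bertini's theorem, $Y^\circ = Y_1^\circ \times_V \cdots \times_V Y_l^\circ$ is smooth. Take its closure in $P \times_{\bar V} \cdots \times_{\bar V} P$, and let $Y$ be a projective resolution of this closure that is an isomorphism over $Y^\circ$.

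\eqref{it:split}~Let $q: P|_V \to V$ and $f_i: Y_i^\circ \to V$ be the projections. The complement in $\bP^{2N+1}$ of any fiber of $f_i$ is a union of $r$ affine open sets. By the Andreotti--Frankel theorem and Poincar\'e duality, its compactly supported cohomology vanishes in degrees${}\le 2N+1-r = N-d$. So the cone of $q_*\bk \to f_{i*}\bk$ lies in $D^{\ge N-d}$. The map $\bk_V \to q_*\bk$ has a retraction by the projective bundle formula. For $N$ large, Lemma~\ref{lem:injdim} extends it to a retraction $f_{i*}\bk \to \bk_V$. By the K\"unneth formula, the tensor product of these maps is the desired retraction.

\eqref{it:kill}~We claim that the divisor $f^*D_i$ is divisible by $n$. Let $v$ be the valuation of a prime divisor of $Y$, and trivialize all line bundles at its generic point. Neither of the vectors $x$, $y$ vanishes on $Y^\circ$, since by~\eqref{eqn:root} the other would then vanish too. Put $\alpha = \min_k v(x_k)$ and $\beta = \min_k v(y_k)$. As the forms have no common zeros, we have $\min_k v(F_{ik}(x)) = n\alpha$ and $\min_k v(G_{ik}(y)) = n\beta$. Thus $v(\sigma_i) = n(\alpha - \beta)$, as claimed.

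Let $R = \bk/n\bk$, and let $j_i$ be the inclusion of the complement of $D_i$. Consider the triangle $R_{D_i}[-2] \to R_{\bar V} \to j_{i*}R \to$. The composition $R_{D_i}[-2] \to f_*R_Y$ corresponds to the class of $f^*D_i$ in $\coh^2_{f^{-1}(D_i)}(Y,R)$, which is zero by the claim. So $R_{\bar V} \to f_*R_Y$ factors through each $j_{i*}R$. Multiplying these factorizations in the algebra $f_*R_Y$, we see that it factors through $j_{1*}R \otimes^L_R \cdots \otimes^L_R j_{l*}R$. Since $D$ has simple normal crossings, this product is $j_*R$.
\end{proof}

\begin{lem}\label{lem:open}
Let $\bar g: \bar V \to X$ be a projective map, and let $g = \bar g \circ j$. Let $\beta: g_!\bk_V \to \cG$ be a morphism in $D(X,\bk)$. If $n\beta$ factors through the natural map $g_!\bk_V \to \bar g_*\bk_{\bar V}$, then $\beta$ factors through a pure object.
\end{lem}
\begin{proof}
We may assume that $\bar V$ is connected. Let $\iota: \cK \to g_!\bk_V$ be the fiber of the natural map. The hypothesis says that $\beta \circ n\iota = 0$. We may therefore replace $\cG$ by the cone of $n\iota$, which is constructible. By Verdier duality, it now suffices to prove the following: if $\alpha: \cG' \to g_*\bk_V$ is a map such that $n\alpha$ lifts to $\bar g_*\bk_{\bar V}$, then $\alpha$ factors through a pure object.

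Let $\Gamma$ be the functor of local cohomology along $D$, so that there is a triangle $\Gamma \to \id \to j_*j^* \to$. The obstruction to lifting $\alpha$ is a map $o: \cG' \to \bar g_*\Gamma(\bk_{\bar V})[1]$. Since $no = 0$, it factors through the connecting map
\[
\bar g_*\Gamma(\bk_{\bar V}/n) \to \bar g_*\Gamma(\bk_{\bar V})[1].
\]
Take $f: Y \to \bar V$ as in Lemma~\ref{lem:root}. Since $\Gamma j_* = 0$, part~\eqref{it:kill} of that lemma shows that $\Gamma(\bk_{\bar V}/n) \to \Gamma(f_*\bk_Y/n)$ is zero. Hence the image of $o$ in $\Hom(\cG', \bar g_*\Gamma(f_*\bk_Y)[1])$ vanishes. In other words, the composition
\[
\cG' \xrightarrow{\alpha} g_*\bk_V \to g_*j^*f_*\bk_Y
\]
lifts to the pure object $\bar g_*f_*\bk_Y$. The second map has a retraction by part~\eqref{it:split}, so $\alpha$ factors through that object.
\end{proof}

\begin{prop}\label{prop:singular}
Let $W$ be a variety that is projective over $X$, and let $B \subset W$ be a smooth closed subvariety. Let $r: \sC(W) \to \cG$ be a morphism in $D(X,\bk)$. If $nr$ factors through the restriction map $\sC(W) \to \sC(B)$, then $r$ factors through a pure object.
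\end{prop}
\begin{proof}
Embed $W$ in the smooth variety $S = X \times \bP^e$, and write it as the zero set of a section $\sigma$ of a vector bundle $\cE$, of rank $k$. Let
\[
V = \{ (u,z) \in \cE^\vee \times \bA^1 \mid \langle u,\sigma\rangle = z(1-z) \}.
\]
The projection $\pi: V \to S$ is smooth of relative dimension $k$, because $V$ has no point with $\sigma = 0$ and $z = \frac12$. In particular, $V$ is smooth.

Let $V_0 \subset V$ be the closed subset where $\sigma = 0$ and $z = 0$. It is the vector bundle $\cE^\vee|_W$. Every fiber of $V \smallsetminus V_0 \to S$ is isomorphic to $\bA^k$, so the composition
\[
(\pi|_{V \smallsetminus V_0})_!\bk[2k] \to \pi_!\bk_V[2k] \xrightarrow{\text{trace}} \bk_S
\]
is an isomorphism. The first map is thus split injective. It follows that the map
\[
\lambda: \pi_!\bk_V[2k] \to (\pi|_{V_0})_!\bk[2k] \cong \bk_W
\]
has a section.

Choose a smooth compactification $\bar\pi: \bar V \to S$, projective over $S$, with simple normal crossings boundary. The composition of $\lambda$ with $\bk_W \to \bk_B$ is integration along the fibers of $\cE^\vee|_B \to B$. Since $B$ is smooth, the fundamental class of the closure of $\cE^\vee|_B$ in $\bar V$ extends this composition to a map $\bar\pi_*\bk_{\bar V}[2k] \to \bk_B$.

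Now push forward to $X$. We have shown that $r \circ \lambda$ satisfies the hypothesis of Lemma~\ref{lem:open}, up to shift. It therefore factors through a pure object. Since $\lambda$ has a section, so does $r$.
\end{proof}

\section{Algebraic models for torsion}
\label{sec:models}

\subsection{Split algebras}

A \emph{split algebra} on a variety $S$ is a constructible sheaf of commutative $\bk$-algebras whose stalks are finite products of copies of $\bk$.

\begin{lem}\label{lem:split-alg}
Let $\cB$ be a split algebra on $S$, let $B \subset S$ be a closed subvariety, and let $\epsilon: \cB \to \bk_B$ be an algebra homomorphism. There is a finite map $\pi: W \to S$ with $\cB \cong \pi_*\bk_W$, and a closed embedding $B \to W$ over $S$ that induces $\epsilon$.
\end{lem}
\begin{proof}
A \emph{point} of $\cB$ is a pair $(x,\chi)$, where $x \in S$, and where $\chi: \cB_x \to \bk$ is an algebra homomorphism. Stratify $S$ by smooth varieties $S_\alpha$ on which $\cB$ is locally constant. The points of $\cB$ over $S_\alpha$ form a finite covering space, which is algebraic by the Riemann existence theorem. Let $U_\alpha$ be the normalization of $\overline{S_\alpha}$ in this covering. On a normal variety, the underived direct image of the constant sheaf from a dense Zariski open set is constant. So the tautological homomorphism on the covering extends to a homomorphism $\cB|_{U_\alpha} \to \bk_{U_\alpha}$.

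Let $U$ be the disjoint union of $B$ and the $U_\alpha$. It is finite over $S$, and it carries a homomorphism $\cB|_U \to \bk_U$. Every point of $\cB$ comes from a point of $U$.

Let $R \subset U \times_S U$ be the set of pairs that give the same point of $\cB$. On $U \times_S U$, there are two homomorphisms from the pullback of $\cB$ to $\bk$. The image of their difference is a constructible subsheaf of the constant sheaf. The set where its stalks are nonzero is constructible and open, hence Zariski open, and its complement is $R$. Thus $R$ is a closed equivalence relation.

Let $W$ be the relative spectrum over $S$ of the equalizer of $\cO_U \rightrightarrows \cO_R$. It is finite over $S$, and its points are the $R$-classes (cf.~\cite{kollar}). Indeed, over the henselization of $S$ at $x$, each $R$-class in the fiber $U_x$ gives an idempotent in this equalizer. Now $\cB$ and $\pi_*\bk_W$ are both subsheaves of the direct image of $\bk_U$. The stalk of either one at $x$ consists of the functions on $U_x$ that are constant on $R$-classes, so they are equal. The required embedding is $B \to U \to W$.
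\end{proof}

\subsection{Approximation by projective varieties}

Let $n > 1$ be an integer with no prime factor invertible in $\bk$, so that $\bk/n\bk = \Z/n$. Let $B_1 \subset B \subset S$ be closed subvarieties. Let $\cT \in \Dbc(S,\Z/n)$ be an object in degrees${}\ge 3$, and let $t: \cT \to \bk_{B_1}$ be a morphism in $D(S,\bk)$. This morphism corresponds to a map $B_1 \to \sE_\cT$ of spaces over $S$. Form the fiber product
\begin{equation}\label{eqn:glued}
\cW = \bk_B \times_{\bk_{B_1}} \sC(\sE_\cT).
\end{equation}
It is the sheaf of cochains on the space obtained by gluing $B$ to $\sE_\cT$ along $B_1$.

\begin{prop}\label{prop:model}
For every $N \ge 1$, there is a projective map $h: W \to S$, a closed embedding $B \to W$ over $S$, and a diagram
\[
\cW \to h_*\bk_W \to \cW_N \to \bk_B
\]
such that the cone of $\cW \to \cW_N$ lies in $D^{\ge N}$, and such that the resulting maps $\cW \to \bk_B$ and $h_*\bk_W \to \bk_B$ are the natural ones.
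\end{prop}
\begin{proof}
{\it Step 1. A strict model for $t$.} Let $\cV = \cT[1]$. Since $R\Hom_\bk(\Z/n,\bk) \cong (\Z/n)[-1]$, we have
\[
\sE_\cT(O) \cong \Map_{D(\Z/n)}(R\Gamma(O,\cV),\Z/n),
\]
and $t$ corresponds to a map $v: \cV \to (\Z/n)_{B_1}$ in $\Dbc(S,\Z/n)$. Represent the cone of $v$ by a bounded complex $\cJ^0 \to \cJ^1 \to \cdots$ of constructible sheaves. Since $\cV \in D^{\ge 2}$, the degree-$0$ cohomology of this complex is $(\Z/n)_{B_1}$. So we may take $\cV$ to be the complex
\[
(\Z/n)_{B_1} \to \cJ^0 \to \cJ^1 \to \cdots,
\]
starting in degree $0$, and $v$ to be the projection onto the first term. Let $\cV^\bullet$ be the cosimplicial sheaf attached to this complex by the Dold--Kan correspondence. Then $v$ is a map from $\cV^\bullet$ to the constant cosimplicial sheaf $(\Z/n)_{B_1}$.

{\it Step 2. The object $\cW$ is the total complex of a cosimplicial split algebra.} For a $\Z/n$-module $L$, let $\varphi(L)$ be the algebra of functions $\Hom(L,\Z/n) \to \bk$. This is covariant in $L$. Applying $\varphi$ to sections and sheafifying, we obtain a cosimplicial split algebra $\varphi(\cV^\bullet)$.

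Since $\Z/n$ is self-injective, the simplicial set $\Hom(\cV^\bullet(O),\Z/n)$ is the space of maps from the complex of sections $\cV(O)$ to $\Z/n$. It receives a natural map from $\sE_\cT(O)$, which is an equivalence for a basis of neighborhoods of each point. Hence $\sC(\sE_\cT) \cong \Tot\, \varphi(\cV^\bullet)$. By naturality, the map from this object to $\bk_{B_1}$ is induced by
\[
\varphi(\cV^\bullet) \xrightarrow{\varphi(v)} \varphi((\Z/n)_{B_1}) \to \bk_{B_1},
\]
where the last map is evaluation at the identity of $\Z/n$. This composition is unital, and hence surjective in each degree. We conclude that $\cW \cong \Tot\, \cB^\bullet$, where $\cB^\bullet$ is the ordinary fiber product $\bk_B \times_{\bk_{B_1}} \varphi(\cV^\bullet)$. The stalk of $\cB^k$ at $x$ is $\bk \times \varphi(\cV^k_x)$ if $x \in B \smallsetminus B_1$, and $\varphi(\cV^k_x)$ otherwise. So each $\cB^k$ is a split algebra.

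{\it Step 3. Passage to a single split algebra.} Let $\Sigma$ be the poset of nonempty subsets $I \subset \{0, \ldots, N\}$. The coface maps make $I \mapsto \cB^{|I|-1}$ into a diagram indexed by $\Sigma$. Let $\cW_N$ be its homotopy limit, and map it to $\bk_B$ through the vertex $\{0\}$. By~\cite[Lemma~1.2.4.17]{lurie}, $\cW_N$ is the $N$th partial totalization of $\cB^\bullet$. It is thus the quotient of the normalized complex by its terms of degree${}>N$, and the cone of $\cW \to \cW_N$ lies in $D^{\ge N}$.

Topologize $\Sigma$ so that the open sets are the upward closed sets. Our diagram is then a sheaf of algebras on $S \times \Sigma$, whose direct image on $S$ is $\cW_N$. Pull it back along the continuous map
\[
\bP^N \to \Sigma, \qquad [z_0 : \cdots : z_N] \mapsto \{ i \mid z_i \ne 0\}.
\]
The result is a split algebra $\cB$ on $S \times \bP^N$. Let $\Delta \subset \bP^N$ be the simplex of points with nonnegative real coordinates. Writing $\pr$ for the projections to $S$, we have pullback maps
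\[
\cW_N \to \pr_*\cB \to \pr_*(\cB|_{S \times \Delta}).
\]
Their composition is an isomorphism: on stalks, this says that the cohomology of a sheaf on $\Delta$ that is constant on open faces is its homotopy limit over the face poset. We obtain maps $\cW \to \pr_*\cB \to \cW_N$ whose composition is the natural one. The induced map $\pr_*\cB \to \bk_B$ comes from an algebra homomorphism $\cB \to \bk_{B \times \{o\}}$, where $o = [1:0:\cdots:0]$. Lemma~\ref{lem:split-alg}, applied to this homomorphism, yields a finite map $W \to S \times \bP^N$ with the desired properties.
\end{proof}

\section{The main theorems}
\label{sec:main}

\subsection{Factoring through a pure object}

All three statements from the introduction will follow from the next result.

\begin{thm}\label{thm:factor}
Let $\cF \in \Dbc(X,\bk)$, and assume that $\cF_\Q$ is pure. Let $\rho: \cA(\cF) \to \cG$ be a morphism to an object of finite injective dimension. Then $\rho \circ \eta_\cF$ factors through a pure object.
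\end{thm}
\begin{proof}
Choose $c \ge 0$ such that $\cF \in D^{\ge -c}$ and~\eqref{eqn:injdim} holds. Choose $m \ge 3c+2$ and a smooth variety $Y$, projective over $X$, such that $\cF_\Q[-m]$ is a summand of $\sC(Y)_\Q$. Replace $\cF$ and $\cG$ by $\cF[-m]$ and $\cG[-m]$. Now $\cF \in D^{\ge m-c}$, and $\Hom(D^{\ge m+c},\cG) = 0$. After clearing denominators, we have maps
\[
a: \cF \to \sC(Y), \qquad b: \sC(Y) \to \cF, \qquad b \circ a = n_0 \cdot \id,
\]
for some integer $n_0 \ge 1$.

Let $Z = \sE_\cF$ and $s = s_\cF$. The map $a$ corresponds to a map $Y \to Z$ of spaces over $X$. Let $\res: \sC(Z) \to \sC(Y)$ be the induced map, so that $\res \circ s = a$. Since $2(m-c-1) \ge m+c$, Lemma~\ref{lem:stable} lets us extend $\rho$ to $\tilde\sC(Z)$. Extend it by zero on $\bk_X$, and denote the result again by $\rho: \sC(Z) \to \cG$. We must show that $\rho s$ factors through a pure object.

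{\it Step 1. A multiple of $\rho$ factors through $\res$.} The map
\[
\theta = n_0\rho - \rho \circ s \circ b \circ \res: \sC(Z) \to \cG
\]
satisfies $\theta s = 0$. It also vanishes on $\bk_X$, because $\Hom(\bk_X,\cF) = 0$. So it factors through the cone $\cQ$ of $\cF \to \tilde\sC(Z)$. By Lemma~\ref{lem:stable}, \eqref{eqn:cartan}, and~\eqref{eqn:layers}, the object $\tau^{<m+c}\cQ$ is killed by a positive integer. Since $\Hom(\cQ,\cG)$ embeds in $\Hom(\tau^{<m+c}\cQ,\cG)$, the map $\theta$ is torsion. Hence $n\rho$ factors through $\res$ for some $n \ge 1$.

We may remove from $n$ the prime factors that are invertible in $\bk$. If $n = 1$, then $\rho s$ factors through $\sC(Y)$, and we are done. Assume from now on that $n > 1$.

{\it Step 2. Extension of $\rho$ to a fiber product.} Let
\[
\cQ_0 = \sC(Y) \times_{\sC(Y)/n} \sC(Z)/n,
\]
and let $\iota: \cK \to \sC(Z)$ be the fiber of $\res$. The natural map $\sC(Z) \to \cQ_0$ is a map over $\sC(Y)$, and on the fibers it induces the reduction map $\cK \to \cK/n$. Its own fiber is therefore $n\iota: \cK \to \sC(Z)$. By Step~1, $\rho \circ n\iota = 0$, so $\rho$ extends to a map $\rho_0: \cQ_0 \to \cG$. Since $\cK/n$ is killed by $n$, the map $n\rho_0$ factors through the projection $\cQ_0 \to \sC(Y)$.

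{\it Step 3. A geometric model for the map $\bk \to \bk/n$.} By~\cite{serre}, there is a smooth connected projective variety $M$ with fundamental group $\Z/n$. The torsion subgroup of $\coh^2(M,\Z)$ is cyclic of order $n$, and it is generated by the class of a line bundle. Write this line bundle as a ratio of two very ample ones. They embed $M$ in a product $\Pi$ of two projective spaces, and the difference $\xi \in \coh^2(\Pi,\bk)$ of the hyperplane classes restricts to our generator. We claim that there is a commutative diagram
\begin{equation}\label{eqn:moore}
\begin{tikzcd}
\bk[-2] \ar[r, "\xi"] \ar[d] & C^*(\Pi,\bk) \ar[r, "\mu"] \ar[d] & \bk[-2] \ar[d] \\
(\bk/n)[-2] \ar[r, "\bar\xi"] & C^*(M,\bk) \ar[r, "\bar\mu"] & (\bk/n)[-2]
\end{tikzcd}
\end{equation}
that exhibits the outer vertical arrow as a retract of the middle one.

Indeed, $\bar\xi$ exists because $n\xi|_M = 0$. Since $\xi|_M$ generates a direct summand $\bk/n$ of $\coh^2(M,\bk)$, there is a map $\bar\mu$ that sends it to $1$. The cohomology of $\Pi$ is free, and $\xi$ is part of a basis, so the induced map $C^*(\Pi,\bk) \to (\bk/n)[-2]$ lifts to a map $\mu$ with $\mu(\xi) = 1$. Both rows compose to the identity. The outer terms are concentrated in a single degree, so there are no further homotopies to check.

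{\it Step 4. Replacing $Z$ by a torsion Eilenberg--Mac Lane space.} Let
\[
B = Y \times \Pi, \qquad B_1 = Y \times M, \qquad \cT = (\cF/n)[-2].
\]
Note that $\cT \in D^{\ge 3}$. The map of presheaves $s \otimes \bar\xi$ corresponds to a map $Z \times M \to \sE_\cT$. Its composition with $B_1 \to Z \times M$ corresponds to $a \otimes \bar\xi$. Using~\eqref{eqn:moore} and the K\"unneth formula, we obtain a commutative diagram
\begin{equation}\label{eqn:cospans}
\begin{tikzcd}
\cF[-2] \ar[r] \ar[d, "a \otimes \xi"'] & \cT \ar[d, "a \otimes \bar\xi"'] & \cT \ar[l, equal] \ar[d, "s_\cT"] \\
\sC(B) \ar[r] \ar[d, equal] & \sC(B_1) \ar[d, equal] & \sC(\sE_\cT) \ar[l] \ar[d] \\
\sC(B) \ar[r] \ar[d, "\id \otimes \mu"'] & \sC(B_1) \ar[d, "\id \otimes \bar\mu"'] & \sC(Z \times M) \ar[l] \ar[d, "\id \otimes \bar\mu"] \\
\sC(Y)[-2] \ar[r] & (\sC(Y)/n)[-2] & (\sC(Z)/n)[-2] \ar[l]
\end{tikzcd}
\end{equation}
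Since~\eqref{eqn:moore} is a retraction, the composite map from the first row to the last is the one induced by $a$ and $s$. On limits of rows, it gives the shift by $[-2]$ of $\cF \xrightarrow{s} \sC(Z) \to \cQ_0$.

{\it Step 5. Enlarging the base.} Choose a closed embedding of $B$ in $S = X \times \bP^e$ over $X$. After composing with a Veronese embedding, we may assume that the hyperplane class $\zeta$ becomes divisible by $n$ on $B$. Let $q: S \to X$ be the projection. Let $\cW$ be the object~\eqref{eqn:glued} attached to the map $q^*\cT \to \bk_{B_1}$ that is adjoint to $a \otimes \bar\xi$. By~\eqref{eqn:stalk}, the natural map $q^*\sC(\sE_\cT) \to \sC(\sE_{q^*\cT})$ is an isomorphism. So $q_*\cW$ is the limit of
\begin{equation}\label{eqn:bigrow}
\sC(B) \to \sC(B_1) \leftarrow \bigoplus_{i=0}^e \sC(\sE_\cT)[-2i].
\end{equation}
The summand with $i = 0$ gives the second row of~\eqref{eqn:cospans}. On the $i$th summand, the map to $\sC(B_1)$ is multiplied by $\zeta^i$. For $i > 0$, this map is divisible by $n$, so its composition with $\id \otimes \bar\mu$ vanishes. We can therefore extend the map from the second row of~\eqref{eqn:cospans} to the last row over all of~\eqref{eqn:bigrow}, by sending the summands with $i > 0$ to zero. Take limits, and compose with $\rho_0$. We obtain maps
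\[
\cF[-2] \to q_*\cW \xrightarrow{r} \cG[-2]
\]
whose composition is $(\rho s)[-2]$. By Step~2, $nr$ factors through $q_*\cW \to \sC(B)$.

{\it Step 6. Conclusion.} Apply Proposition~\ref{prop:model} with $N$ large. The cone of $q_*\cW \to q_*\cW_N$ lies in $D^{\ge N}$, so this map induces a bijection on $\Hom({-},\cG[-2])$. Hence $r$ extends to a map $r_N: q_*\cW_N \to \cG[-2]$, and $nr_N$ still factors through $\sC(B)$. Thus $(\rho s)[-2]$ factors through the composition
\[
\sC(W) \to q_*\cW_N \xrightarrow{r_N} \cG[-2].
\]
By Proposition~\ref{prop:singular}, this composition factors through a pure object.
\end{proof}

\subsection{Summands of direct images}

\begin{thm}\label{thm:perverse}
Let $\cF$ be a perverse sheaf on $X$ with coefficients in $\bk$. The following conditions are equivalent:
\begin{enumerate}
\item There is a smooth variety $Y$, a projective map $f: Y \to X$, and an integer $i$ such that $\cF$ is a direct summand of $\p\coh^i(f_*\bk_Y)$.
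\item $\cF_\Q$ is pure.
\end{enumerate}
\end{thm}
\begin{proof}
The first condition implies the second by the decomposition theorem. For the converse, choose a bounded below injective resolution of $\cA(\cF)$, and let $\cG$ be its quotient by the terms of degree${}\ge 2$. Then $\cG$ has finite injective dimension. We claim that for $\cQ \in \p\Dbc(X,\bk)^{\le 0}$, both maps
\[
\Hom(\cQ,\cF) \to \Hom(\cQ,\cA(\cF)) \to \Hom(\cQ,\cG)
\]
are bijective. For the second, note that $\cQ \in D^{\le 0}$, while the cone of $\cA(\cF) \to \cG$ lies in $D^{\ge 1}$. For the same reason, we may replace $\cA(\cF)$ in the first map by $\cA_k(\cF)$ with $k$ large. By~\eqref{eqn:cartan}, the third term of~\eqref{eqn:layers} vanishes for $i = 1,2$. For $i \ge 3$, it lies in perverse degrees${}\ge i-1$. The claim follows.

By Theorem~\ref{thm:factor}, the map $\cF \to \cG$ factors through a pure object $\cP$, and hence through $\p\tau^{\le 0}\cP$. By the claim, the map $\p\tau^{\le 0}\cP \to \cG$ lifts to a retraction $\p\tau^{\le 0}\cP \to \cF$. So $\cF$ is a summand of $\p\coh^0(\cP)$.
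\end{proof}

\begin{thm}\label{thm:criterion}
For $\cF \in \Dbc(X,\bk)$, the following conditions are equivalent:
\begin{enumerate}
\item $\cF$ is pure.\label{it:pure}
\item $\cF_\Q$ is pure, and there is a continuous map $h: Z \to X$ such that $\cF$ is a direct summand of a shift of $h_*\bk_Z$.\label{it:top}
\item $\cF_\Q$ is pure, and $\eta_\cF: \cF \to \cA(\cF)$ is split injective.\label{it:eta}
\end{enumerate}
\end{thm}
\begin{proof}
Clearly~\eqref{it:pure} implies~\eqref{it:top}, and~\eqref{it:top} implies~\eqref{it:eta} by Lemma~\ref{lem:topological}. Assume~\eqref{it:eta}. By Lemma~\ref{lem:injdim}, Theorem~\ref{thm:factor} applies to a retraction of $\eta_\cF$. It shows that $\id_\cF$ factors through a pure object.
\end{proof}

A perverse sheaf $\cF$ is \emph{torsion-free} if $\cF/p$ is perverse for every prime $p$.

\begin{thm}\label{thm:largep}
Let $\cF$ be a torsion-free perverse sheaf on $X$ whose support has dimension $d$. Assume that all primes $p \le d$ are invertible in $\bk$. Then $\cF$ is pure if and only if $\cF_\Q$ is pure.
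\end{thm}
\begin{proof}
By Theorem~\ref{thm:criterion}, it suffices to extend $\id_\cF$ to $\cA(\cF)$. By Lemma~\ref{lem:injdim}, it suffices to extend it to each $\cA_i(\cF)$. In view of~\eqref{eqn:cartan} and~\eqref{eqn:layers}, this is possible if
\[
\Hom((\cF/p)[-i-1],\cF) = 0
\]
for all primes $p$ that are not invertible in $\bk$ and all $i \ge 2p-1$. Let $\bar\cF = \F_p \otimes^L_\bk \cF$. The group above is isomorphic to $\Ext^i_{\F_p}(\bar\cF,\bar\cF)$, which is dual to $\coh^{-i}_c(X,\bar\cF \otimes \D\bar\cF)$. The perverse sheaves $\bar\cF$ and $\D\bar\cF$ lie in $D^{\ge -d}$, so this group vanishes for $i > 2d$. Since $p > d$, we have $2p-1 > 2d$.
\end{proof}

\begin{rmk}\label{rmk:padic}
Theorems~\ref{thm:perverse} and~\ref{thm:largep} also hold over $\Z_p$, with $\Q_p$ in place of $\Q$. Indeed, suppose that $\cF[\frac1p]$ is a summand of $\Q_p \otimes \cP$, where $\cP = \p\coh^i(f_*\Z_{(p)})$. Choose a torsion-free integral form $\cF'$ of a complementary summand. Clearing denominators gives a map $\cF \oplus \cF' \to \Z_p \otimes \cP$ whose cone $\cT$ is torsion. Let $\cF_0 \in \Dbc(X,\Z_{(p)})$ be the fiber of $\cP \to \cT$. Then $\Z_p \otimes \cF_0 \cong \cF \oplus \cF'$, and $(\cF_0)_\Q \cong \cP_\Q$ is pure. By faithful flatness, $\cF_0$ is perverse, and it is torsion-free if $\cF$ is. Now apply the theorems to $\cF_0$.
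\end{rmk}

\section{Nearby cycles}
\label{sec:nearby}

In this section, $\bk = \Z$. A \emph{gluing datum} consists of finitely generated abelian groups $\Psi$ and $\Phi$ and maps $\can: \Psi \to \Phi$ and $\var: \Phi \to \Psi$ such that $T = \id + \var \circ \can$ is invertible. Taking nearby and vanishing cycles identifies gluing data with perverse sheaves on a disk that are locally constant away from the origin.

Let $C$ be a smooth curve with a marked point $0$, and let $f: Y \to C$ be a projective map with $Y$ smooth. Write $Y_t = f^{-1}(t)$, and write $\phi_f$ for the unshifted vanishing cycles functor. The datum of $\p\coh^{i+1}(f_*\Z_Y)$ at $0$ is
\begin{equation}\label{eqn:datum}
\coh^i(Y_t,\Z) \rightleftarrows \coh^i(Y_0,\phi_f\Z),
\end{equation}
where $t \ne 0$ is close to $0$.

\begin{thm}\label{thm:gluing}
A gluing datum is a direct summand of one of the form~\eqref{eqn:datum} if and only if $T$ is quasi-unipotent on $\Psi_\Q$ and $\Phi_\Q = \operatorname{im} \can_\Q \oplus \ker \var_\Q$.
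\end{thm}
\begin{proof}
The second condition says that the rational perverse sheaf is the sum of an intersection complex and a skyscraper sheaf. So the conditions are necessary, by the monodromy theorem and the decomposition theorem. For the converse, we will find the given datum in a perverse sheaf on an algebraic curve.

Let $\pi$ be the fundamental group of $\bA^1 \smallsetminus \{0,1\}$, based at a point $t$ near $0$, and let $\gamma_0 \in \pi$ be a small loop around $0$. Consider the tensor product of the local system given by the covering $z \mapsto z^e$ with a symmetric power of the first cohomology of the Legendre family. These symmetric powers realize unipotent Jordan blocks of all sizes at $0$. Hence there is a direct sum $\cL$ of such rational local systems with $\cL_t \cong \Psi_\Q \oplus \Psi'_\Q$, where $\gamma_0$ preserves both summands and acts on the first by $T$. Note that $\cL$ is a summand of the cohomology of a smooth projective family, and that $\cL_t$ contains a $\pi$-stable lattice.

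Let $\Psi'$ be the projection of that lattice to $\Psi'_\Q$. Put $\Lambda = \Psi \oplus \Psi'$, and extend $T$ to $\Lambda$ using $\gamma_0$. The quotient $\bar\Lambda$ of $\Lambda$ by its torsion is a lattice in $\cL_t$, so its $\pi$-orbit is finite. If $n$ kills the torsion of $\Lambda$, then
\[
\Lambda \cong \bar\Lambda \times_{\bar\Lambda/n\bar\Lambda} \Lambda/n\Lambda .
\]
Let $w: \pi \to \Z$ be the winding number around $0$. Let $\pi'$ consist of those $\gamma \in \pi$ that preserve $\bar\Lambda$ and act on $\bar\Lambda/n\bar\Lambda$ by $T^{w(\gamma)}$. This is a subgroup of finite index containing $\gamma_0$. It acts on $\Lambda$, by $\gamma$ on the first factor above and by $T^{w(\gamma)}$ on the second.

The covering attached to $\pi'$ is unramified at a puncture over $0$. Let $C$ be the curve obtained by filling in this puncture. Glue the local system $\Lambda$ to the sum of the given datum and the datum $\Psi' \rightleftarrows (T-\id)\Psi'$. The result is a perverse sheaf $\cF$ on $C$, and $\cF_\Q$ is the sum of a skyscraper sheaf and the intersection complex of the pullback of $\cL$. By the decomposition theorem, $\cF_\Q$ is pure. Now apply Theorem~\ref{thm:perverse}.
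\end{proof}

\section{Examples}
\label{sec:examples}

\subsection{Intersection complexes and standard objects}

Let $Z \subset X$ be an irreducible closed subvariety. The perverse sheaf $\IC(Z,\bk)$ is torsion-free, since it has no nonzero subobject supported on a proper closed subset of $Z$. Its rationalization is a shifted summand of the direct image from a resolution. So $\IC(Z,\Z)$ is always a summand of some $\p\coh^i(f_*\Z_Y)$, and $\IC(Z,\Z_p)$ is pure for $p > \dim Z$. This holds even when $\IC(Z,\Z_p)$ is not a summand for any resolution of $Z$; the image of $f$ need not lie in $Z$.

Next, let $j: U \to X$ be any map of varieties. The object $j_*\Z_U/n$ is rationally zero, and it is a shifted summand of the direct image from the product of $U$ with a Moore space. It is therefore pure, and so is its dual. For instance, all standard and costandard sheaves on a flag variety become pure objects of $\Dbc(X,\Z)$ after reduction modulo $n$. Purity thus sees none of the weights that these sheaves carry in the mixed derived category of~\cite{ar}.

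\subsection{A Steenrod obstruction}
\label{ss:steenrod}

Let $p$ be an odd prime, and let $X$ be the product of two copies of $(\C^N \smallsetminus \{0\})/\mu_p$, with $N$ large. Let $x, y \in \coh^2(X,\Z)$ be the standard classes of order $p$. In the range of degrees used below, $\coh^\bullet(X,\F_p)$ is a free module over $\F_p[x,y]$. Choose $\lambda \in \F_{p^2} \smallsetminus \F_p$. The quadratic form $u = (x-\lambda y)(x - \lambda^p y)$ has coefficients in $\F_p$, so it defines a torsion class in $\coh^4(X,\Z)$. Let $\cF$ be the cone of $u: \Z_X[-4] \to \Z_X$. Then $\cF_\Q \cong \Q_X \oplus \Q_X[-3]$ is pure. We claim that $\cF$ is not.

In our range of degrees, $\coh^\bullet(X,\cF/p)$ is the cyclic module $\coh^\bullet(X,\F_p)/(u)$. Let $e$ be its generator. If $\cF$ were pure, this module would be a shifted summand of some $\coh^\bullet(Y,\F_p)$. Apply the Steenrod operation $P^1$ to the relation $ue = 0$, and project back to the summand, which is killed by $u$. The Cartan formula gives $P^1(u)e = 0$, so $u$ divides $P^1(u)$. But $P^1$ is the derivation with $x \mapsto x^p$ and $y \mapsto y^p$, and the value of $P^1(u)$ at $(\lambda,1)$ is $-(\lambda^p - \lambda)^2 \ne 0$. So the second half of conditions~\eqref{it:top} and~\eqref{it:eta} in Theorem~\ref{thm:criterion} cannot be omitted.

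\subsection{A nodal curve}
\label{ss:node}

Let $C$ be a curve with a node, and let $\cF = (\Z/p)_C[1]$. This is a perverse sheaf with $\cF_\Q = 0$. Any map $f$ from a smooth variety to $C$ factors through the normalization. Near the node, $\p\coh^i(f_*\Z)$ is therefore a sum of two perverse sheaves, each supported on one branch. Since $\cF$ is supported on both branches and its endomorphism ring near the node is a field, it is not a summand. Thus Theorem~\ref{thm:perverse} fails for singular $X$.

\begin{thebibliography}{99}

\bibitem{achar} P.~Achar, \emph{How to glue parity sheaves}, preprint, arXiv, 2018.

\bibitem{ar} P.~Achar and S.~Riche, \emph{Modular perverse sheaves on flag varieties II: Koszul duality and formality}, Duke Math. J. \textbf{165} (2016).

\bibitem{agz} D.~Arapura, F.~Greer, and Y.~Zhang, \emph{Failure of the invariant cycle theorem over $\Z$}, arXiv:2602.07302.

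\bibitem{sga4} M.~Artin, A.~Grothendieck, and J.-L.~Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas (SGA~4)}, tome~3, Lecture Notes in Math. \textbf{305}, Springer, 1973.

\bibitem{adf} A.~Asok, B.~Doran, and J.~Fasel, \emph{Smooth models of motivic spheres and the clutching construction}, Int. Math. Res. Not. (2017).

\bibitem{ah} M.~Atiyah and F.~Hirzebruch, \emph{Analytic cycles on complex manifolds}, Topology \textbf{1} (1962).

\bibitem{beilinson} A.~Beilinson, \emph{How to glue perverse sheaves}, in: $K$-theory, arithmetic and geometry, Lecture Notes in Math. \textbf{1289}, Springer, 1987.

\bibitem{bbd} A.~Beilinson, J.~Bernstein, and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem{cadman} C.~Cadman, \emph{Using stacks to impose tangency conditions on curves}, Amer. J. Math. \textbf{129} (2007).

\bibitem{carlsson} G.~Carlsson, \emph{A counterexample to a conjecture of Steenrod}, Invent. Math. \textbf{64} (1981).

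\bibitem{cartan} H.~Cartan, \emph{Alg\`ebres d'Eilenberg--Mac Lane et homotopie}, S\'eminaire Henri Cartan \textbf{7} (1954--55).

\bibitem{hw} C.~Hone and G.~Williamson, \emph{Geometric extensions}, arXiv:2309.11780.

\bibitem{jmw} D.~Juteau, C.~Mautner, and G.~Williamson, \emph{Parity sheaves}, J. Amer. Math. Soc. \textbf{27} (2014).

\bibitem{kollar} J.~Koll\'ar, \emph{Quotients by finite equivalence relations}, in: Current developments in algebraic geometry, MSRI Publ. \textbf{59}, Cambridge Univ. Press, 2012.

\bibitem{lurie} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem{mcnamara} P.~McNamara, \emph{Non-perverse parity sheaves on the flag variety}, preprint, arXiv, 2018.

\bibitem{serre} J.-P.~Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, in: Symposium internacional de topolog\'ia algebraica, Mexico City, 1958.

\bibitem{williamson} G.~Williamson, \emph{Schubert calculus and torsion explosion}, J. Amer. Math. Soc. \textbf{30} (2017).

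\end{thebibliography}

\end{document}
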